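\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newcommand{\e}{{\bf e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\leads}{\rightsquigarrow}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\newcommand{\thm}[1]{\vspace{2mm}\textbf{Theorem #1.}}
\newcommand{\prf}{\vspace{2mm}\textbf{Proof.} }

\begin{document}

\begin{center}
{\bf \large Global Arnold Diffusion in the Problem of Motion\\
of an Asymmetric Top in a Double Force Field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3mm}

A rigid body with a fixed point in two constant force fields has three degrees of freedom and, in general, no continuous symmetry. Under Kovalevskaya's conditions the problem is integrable [1, 2], and Kharlamov and Savushkin [3] solved it in elliptic functions on a four-dimensional invariant manifold. For an arbitrary body, the equilibria and the topology of the energy levels were found in [4]. In a single field the separatrices of an asymmetric body split [5, 6], but the area integral survives. Arnold's mechanism of instability [7] was applied in [8] to a body with attachments. For a fast symmetric body, irregular motions of the angular momentum were predicted in [9] and observed numerically in [10].

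We prove that global Arnold diffusion occurs for \emph{every} body with distinct moments of inertia, in \emph{any} two or more independent constant fields, on \emph{every} sufficiently high energy level $h$. According to the averaging principle, the direction of the angular momentum of a fast top precesses along a fixed circle. We show that it can instead visit any prescribed sequence of small discs on the sphere, each transition taking time $O(\sqrt h\ln h)$ (Theorem 9). Moreover, each such level contains a motion along which this direction is everywhere dense in the sphere. In this last statement, for an explicit nowhere dense set of fields, we have to leave out small neighbourhoods of at most four points (Theorem 10).

We use the scattering map of [11], a separatrix map of the type studied in [12], and shadowing based on recurrence, as in [13]. The density comes from a symplectic blender, an idea of [14]. Blenders gave locally dense orbits in the three-body problem [15] and, combined with control theory, globally dense orbits for generic perturbations of direct products [16]. Here the perturbation is given, and the connections found by the usual Melnikov method may cover only a thin belt of the sphere. The main new step is Theorem 4, which produces transversal loops with a drift of either sign at every latitude other than the equator and the poles, with no genericity assumption.

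Let the principal moments of inertia at the fixed point satisfy $I_1<I_2<I_3\leqslant I_1+I_2$ (the last inequality holds for any mass distribution), and let $\e_1,\e_2,\e_3$ be the principal axes. Denote by $g\in SO(3)$ the position of the body, and by $\Omega$ and $M=I\Omega$ its angular velocity and momentum in the moving frame. The momentum in space is $m=gM$, and its direction is $n=m/|m|$. Constant forces $\alpha_j$ applied at points $r_j$ of the body have the potential
$$
U=-\sum_j(gr_j,\alpha_j)=-\sum_{i=1}^3(g\e_i,P\e_i),\qquad Pv=\sum_j(r_j,v)\alpha_j. \eqno(1)
$$
If $\rank P\leqslant1$, the area integral keeps $n$ in a closed hemisphere. We assume from now on that $\rank P\geqslant2$. For two fields this means $r_1\times r_2\ne0$ and $\alpha_1\times\alpha_2\neq0$.

Take $I_2=1$, put $\ve=1/(2h)$, multiply the momenta by $\sqrt\ve$, and divide the time by $\sqrt\ve$. Writing $I^{-1}={\rm diag}\,\{1+a_1^2,1,1-a_3^2\}$ with $a_1,a_3>0$, we obtain
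$$
\begin{array}{c}
\dot gv=g(\Omega\times v),\qquad \dot m=\ve\tau,\qquad \tau=\sum_i g\e_i\times P\e_i,\\[2mm]
\frac12|M|^2+Q+\ve U=\frac12,\qquad Q=\frac12(a_1^2M_1^2-a_3^2M_3^2).
\end{array} \eqno(2)
$$
The sum $\tau$ may be computed in any orthonormal basis of the body. We denote by $\varphi^t$ the flow on the energy level (2) and put
$$
\lambda=a_1a_3,\qquad \nu=\frac{\pi}{2\lambda},\qquad \sigma=\frac1{\sinh\nu},\qquad \sigma'=\frac1{\cosh\nu}.
$$
Since $I_3-1\leqslant I_1$, we have $\lambda^2=(1-I_1)(I_3-1)/(I_1I_3)<1$. Therefore
$$
\sigma<1/2. \eqno(3)
$$

The separatrices of the Euler top are labelled by the four unit vectors $k=(k_1,0,k_3)$ with $Q(k)=0$. Put $\e=\e(k)={\rm sgn}(k_1k_3)\,\e_2$ and $l=\e\times k$. For a positively oriented orthonormal frame $R=(w_1,w_2,n)$ in space, let $R^t=(w_1^t,w_2^t,n)$ be the frame turned about $n$ by the angle $t$. Consider the motion
$$
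M=\e\tanh\lambda t+k\sech\lambda t,\qquad (gl,\;g(M\times l),\;gM)=R^t, \eqno(4)
$$
and introduce the functions of the frame
$$
\begin{array}{l}
L_k=2\nu\,[(n+\sigma w_1,Pk)+\sigma'(w_2,P\e)],\\[1mm]
J_k=2\nu\,[(n+\sigma w_1)\times Pk+\sigma'w_2\times P\e],\\[1mm]
F_k=\Delta-\frac{d}{dt}L_k(R^t)\big|_{t=0},\qquad \Delta=2(n,P\e).
\end{array} \eqno(5)
$$
The derivative of $L_k$ under rotation of the frame about any axis is the projection of $J_k$ to that axis. Finally, put $\chi_\e(g)=\sum_i g(\e_i\times\e)\times P\e_i$. Along a uniform rotation with $\Omega=\e$ we have $\dot\chi_\e=\tau-g\e\times P\e$.

\thm{1} {\it Formulas $(4)$ define motions of the unperturbed system. Along them
$$
\lim_{T\to\infty}\Big[\int_{-T}^T\tau\,dt-\chi_\e(g(T))+\chi_{-\e}(g(-T))\Big]=J_k(R),\qquad
\int_{-\infty}^{\infty}(\nabla Q,g^{-1}\tau)\,dt=F_k(R).
$$}

\prf Substitution shows that $\dot M=M\times\Omega$ and $\Omega-M=\nabla Q=\lambda l\sech\lambda t$. Hence $n=gM$ is constant and the derivative of $gl$ is $g(M\times l)=n\times gl$, which gives (4). In the basis $l,\,M\times l,\,M$ we find
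$$
\tau=w_1^t\times Pl+w_2^t\times P(\e\sech\lambda t-k\tanh\lambda t)+n\times P(\e\tanh\lambda t+k\sech\lambda t).
$$
Integrate the first term directly and the term with $w_2^t\tanh\lambda t$ by parts. In the limit, the boundary terms cancel the terms with $\chi$. What remains is evaluated by the following integrals over the real line:
$$
\int\sech\lambda t\,dt=2\nu,\qquad \int\sech\lambda t\cos t\,dt=2\nu\sigma',\qquad \int\lambda\sech^2\lambda t\cos t\,dt=2\nu\sigma .
$$
The second integrand in the theorem equals $\lambda\sech\lambda t\,[(n,P(M\times l))-(w_2^t,PM)]$. Its integral is $\Delta-2\nu\sigma(w_2,Pk)+2\nu\sigma'(w_1,P\e)=F_k$. $\square$

\vspace{2mm}

For $\ve=0$ each of the two sets $\{M=\e\}$, $\e=\pm\e_2$, is a copy of $SO(3)$ with an isometric flow and with normal exponents $\pm\lambda$. The theory of normally hyperbolic manifolds [17, 18] gives the following. For small $\ve$ these sets continue to compact invariant manifolds $\Lambda^\e$; let $\Lambda$ be their union. The stable and unstable manifolds of $\Lambda$ are hypersurfaces in the energy level. They are foliated by curves $W^s(x)$ and $W^u(x)$, whose points approach the trajectory of $x\in\Lambda$ exponentially. All these objects have any prescribed finite smoothness, jointly with $\ve$.

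Straightening them, we obtain near $\Lambda$ coordinates $|\xi|,|\eta|\leqslant\eta_0$, $z\in\Lambda$, with a small fixed $\eta_0$, in which
$$
\dot\xi=\lambda_u\xi,\quad \dot\eta=-\lambda_s\eta,\quad \dot z=Y(z)+\xi\eta Y_1,\qquad \lambda_{u,s}=\lambda+O(|\xi|+|\eta|+\ve). \eqno(6)
$$
The local curves $W^u(x)$ and $W^s(x)$ are $\{\eta=0,z=x\}$ and $\{\xi=0,z=x\}$. The restriction of the symplectic form to $\Lambda$ is closed, nowhere zero, and annihilated by $Y$. So the flow on $\Lambda$ preserves a volume, and its recurrent points are dense. On $\Lambda^\e$ put $\bar m=m-\ve\chi_\e$. Then
$$
\bar m=n+O(\ve),\qquad \dot{\bar m}=\ve\,\bar m\times P\e+O(\ve^2). \eqno(7)
$$

We call a point of $W^u(x)\cap W^s(x')$ a \emph{connection} if $W^u(x)$ is transversal there to $W^s(\Lambda)$. By invariance of the symplectic form, the tangent space of $W^{u,s}(\Lambda)$ is the skew-orthogonal complement, in the energy level, of the tangent to its fibre. Hence transversality means that the tangents to the two fibres have a nonzero skew product. This condition is symmetric, so $x\mapsto x'$ extends to a local diffeomorphism of $\Lambda$, the \emph{scattering map} [11].

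Write $x\leads x'$ if $x'$ is obtained from $x$ by finitely many scattering maps and maps $\varphi^t$, $t\in\mathbb R$. If $\iota(g,M)=(g,-M)$ is the time reversal, then $x\leads x'$ implies $\iota x'\leads\iota x$.

Next we choose coordinates on the sphere. Put $q=P\e_2$ and define the set
$$
E=\{\pm q/|q|\}\quad\hbox{if }q\ne0,\qquad E=\{Pk/|Pk|\}_k\quad\hbox{if }q=0.
$$
In the second case $E$ has four points, since $\rank P=2$. Take a vector $\gamma\in E$ as the vertical. Let $\theta$ be the longitude of $n$ and let $y=(n,\gamma)$. Let $R_0(n)$ be the frame in which $w_1$ points south and $w_2$ points east. Denote by $u_k\in\mathbb C$ and $v_k\in\mathbb R$ the horizontal and vertical parts of $2\nu Pk$. Put $\varkappa=2(P\e,\gamma)$ and $b=\nu\sigma'\varkappa$. Then $\Delta=\varkappa y$, and $0<|b|<|\varkappa|$ if $q\neq0$. From (5) we get
$$
\begin{array}{c}
L_k(R_0^t)=c_k+\re(e^{-it}Z_k),\qquad c_k=\sqrt{1-y^2}\,\re(u_ke^{-i\theta})+v_ky,\\[2mm]
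\displaystyle Z_k=\frac\sigma2\big[(y+1)u_ke^{-i\theta}+(y-1)\bar u_ke^{i\theta}\big]-\sqrt{1-y^2}\,(\sigma v_k-ib).
\end{array} \eqno(8)
$$
Where $|\Delta|<|Z_k|$, the function $t\mapsto L_k(R_0^t)-t\Delta$ has two nondegenerate critical points modulo $2\pi$. Up to constant multiples of $\Delta$, its critical values are
$$
f_k^\pm=c_k-\Delta\arg Z_k\pm\rho_k,\qquad \rho_k=\sqrt{|Z_k|^2-\Delta^2}+\Delta\arcsin\frac{\Delta}{|Z_k|}. \eqno(9)
$$

Away from the poles, define a section $\Sigma^\e\subset\Lambda^\e$ by requiring that $g\e_1$ point south at the point $g\e$. As coordinates $\theta,y$ on it we take the longitude and the height of $\bar m$. Put $X_f=f_\theta\partial_y-f_y\partial_\theta$.

Let $\Pi_k$ be the section $\{M_2=0\}$ of the energy level near $M=k$, with the coordinates $Q$ and $R=(gl,g\e,gk)$. The manifolds $W^u(\Lambda^{-\e})$ and $W^s(\Lambda^\e)$ first meet it along graphs $Q=Q_k^u(R)$ and $Q=Q_k^s(R)$.

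\thm{2} {\it We have $Q_k^u-Q_k^s=\ve F_k+O(\ve^2)$ in the $C^2$ norm. Over compact parts of the domain $|\Delta|<|Z_k|$, $|y|<1$, there are two families of connections from $\Lambda^{-\e}$ to $\Lambda^\e$. Locally they induce maps $\Sigma^{-\e}\to\Sigma^\e$ of the form
$$
{\rm id}+\ve X_f+O(\ve^2),\qquad f=f_k^\pm+{\rm const}\cdot(n,q),
$$
with the remainder estimated in $C^1$.}

\prf We compare $Q$ and $m$ at a point of $W^{u,s}(x)$ with their values at $x$ by integrating $\dot Q=\ve(\nabla Q,g^{-1}\tau)$ and $\dot m=\ve\tau$ along the two trajectories. The integrals of the differences converge exponentially, uniformly in $\ve$. Also $Q=O(\ve^2)$ on $\Lambda$. So Theorem 1 gives the terms of first order in $\ve$, namely $\ve F_k$ for $Q^u_k-Q_k^s$ and $\ve J_k$ for $\bar m(x')-\bar m(x)$. The remainders are estimated by smoothness in $\ve$.

The surface swept by $W^u(x)$ cuts $\Pi_k$ along a curve whose frame is $C^1$-close to $R^t$. Hence each simple zero $t$ of $F_k(R_0^t)$ gives a connection. These zeros are the critical points used in (9).

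To reach the connection from $\Sigma^{-\e}$ we move along $\Lambda^{-\e}$ for the time $t+{\rm const}$. To return to $\Sigma^\e$ we move along $\Lambda^\e$ for the time $-t+{\rm const}$. By (7) the total increment of $\bar m$ is
$$
\ve\,[J_k(R_0^t)-(2t+{\rm const})\,n\times P\e]+O(\ve^2).
$$
Rotations about $\gamma$ and about the eastward vector take $R_0(n)$ to frames of the same family, and $t$ is a critical point. Therefore the vertical and eastward components of the bracket are $f_\theta$ and $-\sqrt{1-y^2}\,f_y$. $\square$

\vspace{2mm}

If $q=0$, then $\Delta=0$ and $|Z_k|=2\nu\sigma|n\times Pk|$, so Theorem 2 applies on all of $S^2\setminus E$. If $q\ne0$, it may apply only near the equator. In Theorems 3--5 we assume $q\neq0$ and construct \emph{loops}, which follow two separatrices in succession.

For $s=\pm1$ put $k'=s(k_1,0,-k_3)$, so that $\e(k')=-\e(k)$. We fix $s$ in such a way that
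$$
\re(u_k\bar u_{k'})\geqslant0. \eqno(10)
$$
The left-hand side is the same for all $k$ and changes sign with $s$. Since $k,k',\e$ form a basis and $\rank P\geqslant2$, the numbers $u_k,u_{k'}$ are not both zero. For a frame $R$ with $s\Delta>0$ and a phase $\beta$, introduce the function
$$
\Phi(t_1,t_2)=L_k(R^{t_1})+L_{k'}(R^{t_2+\beta})+T\Delta+\frac s\lambda e^{-\lambda T},\qquad T=t_2-t_1. \eqno(11)
$$
Put $J=J_k(R^{t_1})+J_{k'}(R^{t_2+\beta})$. At a critical point of $\Phi$ we have $(J,n)=0$. If $R=R_0(n)$, then $(J,\gamma)=\Phi_\theta$.

\thm{3} {\it Let $\beta=\lambda^{-1}\ln(1/\ve)+\beta_k$, with a suitable constant $\beta_k=\beta_{-k}$. For small $\ve$, each nondegenerate critical point of $\Phi$ generates connections from $\Lambda^{-\e}$ to itself. Any point of $\Lambda^{-\e}$ with the direction $n$ is taken by the flow, in bounded time, to a point $x$ for which such a connection gives $x\leads x'$ with
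$$
\bar m(x')-\bar m(x)=\ve J+o(\ve).
$$
This holds uniformly over compact families of nondegenerate critical points with parameters $R$ and $\beta\bmod2\pi$.}

\prf Put $W=(Q-Q^s_k)/\ve$ on $\Pi_k$ and $W'=(Q-Q^u_{k'})/\ve$ on $\Pi_{k'}$. Let $sW$ range over a compact part of $(0,\infty)$. We first show that the flow maps these points of $\Pi_k$ to $\Pi_{k'}$ and that, in the $C^1$ norm,
$$
W'=W+o(1),\qquad R'=R^{T+\beta}+o(1),\qquad\hbox{where}\quad W=se^{-\lambda T}. \eqno(12)
$$

Consider the Euler top with $Q=\ve W$. It preserves the sign of $M_1$ if $s=1$ and the sign of $M_3$ if $s=-1$. So the trajectory leaves the saddle $M=\e$ along the separatrix $k'$. Let $T_0$ be the time of flight between the sections. Near the saddle the principal part of $M-\e$ is $2e^{-\lambda t}k+2e^{\lambda(t-T_0)}k'$, whence
$$
|Q|=8a_1^2k_1^2e^{-\lambda T_0}(1+o(1)).
$$
At the saddle the moving bases (4) for $k$ and $k'$ differ by a constant rotation about $\e$, the same for $k$ and $-k$. Thus $R'=R^{T_0+{\rm const}}+o(1)$. This is (12), in the $C^0$ norm, for the Euler top.

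Now take the perturbed system. The passages from $\Pi_k$ to $|\eta|=\eta_0$ and from $|\xi|=\eta_0$ to $\Pi_{k'}$ take bounded time and preserve $W^s(\Lambda)$ and $W^u(\Lambda)$, respectively. Hence $\xi/(\ve W)$ at the entrance and $\eta/(\ve W')$ at the exit are nonvanishing smooth functions of the point and of $\ve$.

Between the entrance and the exit use the variables $\ln|\xi|$ and $\ln|\eta|$, together with coordinates on $\Lambda$ in which the unperturbed periodic flow is a translation. By (6), the vector field then differs from a constant one by $O(|\xi|+|\eta|+\ve)$, together with its first two derivatives. The integral of this bound over the passage is bounded independently of $\ve$. Gronwall's inequality now has two consequences. The map $(R,W)\mapsto(R',W')$ is uniformly bounded in $C^2$, and it differs from the map for the Euler top by $O(\ve\ln(1/\ve))$. Interpolation between $C^0$ and $C^2$ proves (12).

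By Theorem 2, the trace on $\Pi_k$ of the surface swept by an unstable fibre is a curve with frame $R^{t_1}+O(\ve)$ and with $W=F_k(R^{t_1})+O(\ve)$. Its image meets $W^s(\Lambda^{-\e})$ where $W'+F_{k'}(R')+O(\ve)=0$. In the limit we obtain
$$
F_k(R^{t_1})=se^{-\lambda T},\qquad se^{-\lambda T}+F_{k'}(R^{t_2+\beta})=0.
$$
These are the equations $\Phi_{t_1}=\Phi_{t_2}=0$. Since $\Phi_{t_1t_2}\ne0$, the first one determines $t_2(t_1)$. The second one then has a simple zero exactly when the critical point is nondegenerate. By the $C^1$ estimate this zero persists and gives a connection.

Let the connecting trajectory cross $\Pi_k$ at $t=0$ and $\Pi_{k'}$ at $t=T_0=\lambda^{-1}\ln(1/\ve)+O(1)$. At these instants it is $O(\ve)$-close to two motions (4). Deviations grow no faster than $e^{4\lambda|t|/3}$, so it is $O(\ve^{1/3})$-close to them on the intervals $|t|\leqslant T_0/2$ and $|t-T_0|\leqslant T_0/2$.

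Let $x$ be the base of its unstable fibre at $t=-T_0/2$, and let $x'$ be the base of its stable fibre at $t=3T_0/2$. At these instants the trajectory is $O(\ve^{1/3})$-close to $x$ and $x'$, and its momentum differs from theirs by $O(\ve^{4/3})$. Integrate $\dot m=\ve\tau$ over the two intervals and apply Theorem 1. The terms $\chi_\e$ at the common end cancel, and we obtain the stated increment of $\bar m$. $\square$

\vspace{2mm}

As the energy grows, $\beta$ runs through all values modulo $2\pi$. We therefore need useful loops for every $\beta$.

\thm{4} {\it Let $0<|y|<1$, $s\Delta>0$, $R=R_0(\theta,y)$, and let $\beta$ be arbitrary. For some $\theta$ the function $\Phi$ has a nondegenerate critical point with $\Phi_\theta>0$. For some $\theta$ it has one with $\Phi_\theta<0$.}

\prf The function $s\Phi$ is invariant under the simultaneous shift of $t_1,t_2$ by $2\pi$, and it tends to $+\infty$ as $|T|\to\infty$. Its minimum $\Phi_*(\theta)$ is therefore a continuous periodic function. Modulo this shift, the minimum points $(\theta,t_1,t_2)$ form a compact subanalytic set. By definable choice and analytic cell decomposition [19], finitely many points divide the circle into intervals on which a minimum point can be chosen analytically in $\theta$. There $\Phi_*'=s\Phi_\theta$. So it suffices to prove that, on each interval, $\Phi_*$ is not constant and the Hessian determinant of $\Phi$ does not vanish identically.

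Put $W=se^{-\lambda T}$ and define real functions $A_j,B_j$ by
$$
A_1+iB_1=e^{-it_1}Z_k,\qquad A_2+iB_2=e^{-i(t_2+\beta)}Z_{k'}.
$$
Neither $Z_k$ nor $Z_{k'}$ vanishes identically, because $b\ne0$. The equations of a critical point are
$$
B_1=\Delta-W=-B_2. \eqno(13)
$$
We shall use twice the fact that $T$, $e^{iT}$, $e^{-\lambda T}$ are algebraically independent over $\mathbb C$ for any nonconstant analytic function $T(\theta)$.

Suppose that $\Phi_*$ is constant. The field generated over $\mathbb C$ by $e^{i\theta},e^{it_1},e^{it_2}$ has transcendence degree at most two, because of the nontrivial relation $B_1+B_2=0$. It contains $e^{iT}$. It contains $e^{-\lambda T}$ by (13), and it contains $T$ by (11), since $\Delta\ne0$. Hence $T$ is constant. Minimizing in $t_1$ with this $T$, we get
$$
|Z_k+\zeta Z_{k'}|^2=(c_k+c_{k'}+{\rm const})^2,\qquad \zeta=e^{-i(T+\beta)}.
$$
By (8), comparison of the coefficients of $e^{-2i\theta}$ gives
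$$
-\sigma^2(u_k+\zeta u_{k'})(u_k+\bar\zeta u_{k'})=(u_k+u_{k'})^2.
$$
The modulus of the left-hand side is at most $2\sigma^2(|u_k|^2+|u_{k'}|^2)$. By (10), the modulus of the right-hand side is at least $|u_k|^2+|u_{k'}|^2>0$. This contradicts (3).

Suppose now that the Hessian determinant vanishes identically, that is,
$$
(A_1-\lambda W)(A_2-\lambda W)=\lambda^2W^2. \eqno(14)
$$
By (13), $A_1^2=|Z_k|^2-(W-\Delta)^2$ and $A_2^2=|Z_{k'}|^2-(W-\Delta)^2$. Write (14) as $A_1A_2-\lambda W(A_1+A_2)=0$ and multiply the four expressions obtained by changing the signs of $A_1,A_2$. We find
$$
A_1^4A_2^4-2\lambda^2W^2A_1^2A_2^2(A_1^2+A_2^2)+\lambda^4W^4(A_1^2-A_2^2)^2=0.
$$
This is an equation of degree eight in $W$ over the field $\mathbb C(e^{i\theta})$, with the leading coefficient $1+4\lambda^2$. So $W$ is algebraic over this field, and then so are $A_j$, $B_j$, and $e^{iT}$. Thus $e^{iT}$ and $e^{-\lambda T}$ are algebraically dependent. Again $T$ is constant, and the right-hand side of (14) is a nonzero constant.

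Now $A_1^2$ is a trigonometric polynomial of degree exactly two if $u_k\ne0$, and a constant if $u_k=0$. The same holds for $A_2^2$ and $u_{k'}$. If just one of $u_k,u_{k'}$ is nonzero, then just one factor in (14) is constant, which is impossible. If both are nonzero, continue (14) as an identity between algebraic functions of $e^{i\theta}$. Both factors tend to infinity as $e^{i\theta}\to\infty$, which is also impossible. $\square$

\vspace{2mm}

Only the poles remain. Put $G(T)=\sigma\big||u_k|+|u_{k'}|e^{iT}\big|$. We call $P$ \emph{regular} if
$$
(P\e_1\times q,\,P\e_3\times q)\ne0\quad\hbox{and}\quad 2|q|\hbox{ is not a critical value of }G'+G''/\lambda .
$$
The first condition says that $q\neq0$ and $|u_k|\ne|u_{k'}|$. Then $G'+G''/\lambda$ is analytic and periodic, so it has finitely many critical values. Multiplying $P\e_2$ by a positive factor does not change $G$. Hence the regular operators form an open dense set, both among operators of rank two and among those of rank three.

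\thm{5} {\it Let $P$ be regular and let $n$ be the pole at which $s\Delta>0$. For every $\beta$, at least one of the functions $\Phi$ corresponding to $k$ and $-k$ has a nondegenerate critical point with $J\ne0$.}

\prf For fixed $T$, the minimum of $s\Phi$ in $t_1$ is nondegenerate. Up to a constant it equals
$$
2|q|T+\lambda^{-1}e^{-\lambda T}-G(T+{\rm const}).
$$
If the minimum of this function were degenerate, its first three derivatives would vanish. This would give $G'''+\lambda G''=0$ and $2|q|=G'+G''/\lambda$, contrary to regularity. So the minimum $(t_1,t_2)$ of $s\Phi$ is nondegenerate. Then $(t_1+\pi,t_2+\pi)$ is a nondegenerate minimum for $-k$.

Regard $u_k,u_{k'}$ as horizontal vectors, and let $w,w'$ be the second vectors of the frames $R^{t_1},R^{t_2+\beta}$. By (5), the vectors $J$ for $k$ and $-k$ differ by
$$
2\,[n\times(u_k+u_{k'})+b(w-w')\times\gamma].
$$
If both vanish, then $u_k+u_{k'}=\pm b(w-w')$. The equation $\Phi_{t_1}+\Phi_{t_2}=0$ reads $(w,u_k)+(w',u_{k'})=0$. Therefore
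$$
0=(w+w',u_k+u_{k'})+(w-w',u_k-u_{k'})=\pm b^{-1}(|u_k|^2-|u_{k'}|^2),
$$
which again contradicts regularity. $\square$

\vspace{2mm}

We return to an arbitrary $P$ of rank at least two and join the connections into chains. Say that $x$ \emph{jumps} to $x'$ if the following holds for some $0\leqslant t\leqslant K_0\ln(1/\ve)$. The map $\varphi^t$ takes a point of the local curve $W^u(x)$ with $|\xi|\leqslant\eta_0/2$ to a point of the local curve $W^s(x')$ with $|\eta|\leqslant\eta_0/2$, and the image of $W^u(x)$ meets $W^s(\Lambda)$ there at an angle at least $\ve^{K_0}$. In this case $x\leads x'$.

Over such times the first two derivatives of $\varphi^{\pm t}$ are bounded by powers of $1/\ve$. So, for a suitable constant $K_0$, any compact family of connections from Theorems 2 and 3, extended by bounded shifts along $\Lambda$, consists of jumps.

For small $\delta>0$ let $D_\delta$ be the set of $x\in\Lambda$ for which ${\rm dist}(n,E)>\delta$. If $q\ne0$, we require in addition that
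$$
|(n,\gamma)|<y_0\quad\hbox{or}\quad s(n,P\e)>0,\qquad\hbox{where }x\in\Lambda^{-\e}. \eqno(15)
$$
The constant $y_0>0$ depends only on $I,P$ and is chosen in the next proof. If $P$ is regular, we also allow $\delta=0$ and define $D_0$ by (15) alone. The sets $D_\delta$ are open and invariant under $\iota$. The map $n$ on each $\Lambda^\e$ is close to the fibration $g\mapsto g\e$, so it is onto. Hence $n(D_\delta)$ contains all points farther than $\delta$ from $E$, and $n(D_0)=S^2$.

\thm{6} {\it For any $\delta,\delta_1,K_1>0$ there is $K$ with the following property for small $\ve$. Let $x,x_*\in D_\delta$. By jumps and forward motion along $\Lambda$, of total duration at most $K\ve^{-1}\ln(1/\ve)$, the point $x$ can be brought to a point of the component of $\Lambda$ containing $x_*$ at which $|n-n(x_*)|<\delta_1$. This remains true if every jump is followed by an arbitrary displacement of size at most $\ve^2$, and if the motion along $\Lambda$ before and after every jump must last at least $K_1\ln(1/\ve)$. The constant $K_0$ for these jumps does not depend on $K_1$.}

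\prf Let $q=0$. By (7), the compulsory motion changes $\bar m$ by $o(\ve)$. We have $f_k^\pm=c_k\pm\rho_k$, $c_{-k}=-c_k$, and $\rho_{-k}=\rho_k$. Take separatrices $k,j$ with $\e(j)=-\e(k)$. The four jumps with the functions $f_k^+,f_j^+,f_k^-,f_{-j}^-$, in cyclic order, move $n$ by $2\ve X_{c_k}+o(\ve)$. The fields $X_{c_k}$ generate rotations in both senses about two distinct axes. Together with their bracket they span every tangent plane. By the Rashevskii\,--\,Chow theorem, any two points of $S^2\setminus E$ are joined in $S^2\setminus E$ by finitely many arcs of these rotations. By compactness, finitely many such paths serve for all $x,x_*$ with accuracy $\delta_1/2$. Each path is followed with error $o(1)$ by $O(1/\ve)$ jumps, as in Euler's polygon method. One more jump changes the component if necessary.

Let $q\ne0$. On the equator each $Z_k$ has finitely many zeros. Near any other point of it, Theorem 2 provides pairs of successive jumps corresponding to the sixteen functions
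$$
f_k^\pm+f_j^\pm,\qquad \e(k)=\e_2,\quad\e(j)=-\e_2, \eqno(16)
$$
with independent signs. By (9), their sum vanishes on the equator. Choose $k$ with $u_k\ne0$. By (8), the function $\rho_k=|Z_k|$ is constant on no arc of the equator. At a point where $\partial_\theta\rho_k\ne0$, the $\theta$-derivatives of the functions (16) are not all equal and have zero sum. So they take both signs. Hence there are $y_0>0$ and an interval of longitudes in which, for $|y|\leqslant2y_0$, a pair of jumps changes $y$ by at least $c\ve$ in either prescribed direction, with $c>0$. A single jump there changes the component.

For $y_0/2\leqslant|y|\leqslant1-\delta^2/4$, on the component $\Lambda^{-\e}$ with $s(n,P\e)>0$, Theorems 3 and 4 give loops with the same effect on $y$. By compactness in $y$ and $\beta$, each is available in a rectangle in $(\theta,y)$ whose size, like $c$, is bounded below.

By (7), the motion along $\Lambda$ brings $\theta$ to the middle of the required rectangle in time $O(1/\ve)$ and changes $y$ by only $O(\ve)$. Then we make about $c_1/(\ve\ln(1/\ve))$ jumps, separated by the compulsory motion. For small $c_1>0$ the point stays in the rectangle, and $y$ moves in the chosen direction by at least $c_2/\ln(1/\ve)$, with $c_2>0$. Such a cycle takes time $O(1/\ve)$. In $O(\ln(1/\ve))$ cycles we go to the equator, change the component if necessary, and go to the height of $x_*$, stopping as soon as the required height is passed. A last motion along $\Lambda$ adjusts $\theta$. $\square$

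\vspace{2mm}

The accuracy $\delta_1$ in Theorem 6 is fixed before $\ve$. We now remove this restriction.

\thm{7} {\it Let $\delta>0$ be small, or let $P$ be regular and $\delta=0$. For all small $\ve$, any two nonempty open sets $V,V'\subset D_\delta$ contain points $x,x'$, respectively, with $x\leads x'$.}

\prf Call a local diffeomorphism in the variables $\theta,y$ \emph{realizable} if, on compact sets, it is a $C^1$ limit as $\ve\to0$ of maps $S_\ve$ of $\Sigma^{\e_2}$ such that $x\leads S_\ve(x)$. Compositions and $C^1$ limits of realizable maps are realizable. Call a function $f$ \emph{admissible} if the forward flow of $X_f$ is realizable. By the Lie\,--\,Trotter formula, the admissible functions form a convex cone.

By (7), the iterates of the return map of $\Sigma^{\e_2}$ and of its inverse show that $\pm(n,q)$ are admissible. Then, by Theorem 2, the functions (16) are admissible. If $q\ne0$, so are their copies rotated about the vertical.

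We claim that there are a point $n_0$, lying on the equator if $q\ne0$, and functions $f_0,f_1,f_2$ near it with three properties. The function $f_0$ has a nondegenerate saddle at $n_0$. The differentials of $f_1,f_2$ at $n_0$ are independent. The function $f_0+p_1f_1+p_2f_2$ is admissible for all small $p_1,p_2$.

If $q=0$, the sixteen functions (16) have zero sum, so every linear combination of $c_k,\rho_k,c_j,\rho_j$ is admissible. Choose $n_0\notin E$ at which $f_1=c_k$ and $f_2=c_j$ are local coordinates. Since $\rho_k=\sigma\sqrt{4\nu^2|Pk|^2-c_k^2}$ has a negative second derivative in $c_k$, we can take for $f_0$ the function $\rho_k-\rho_j$ minus its linear part in $c_k,c_j$.

If $q\ne0$, take $k$ with $u_k\neq0$ and choose the origin of $\theta$ so that $u=\sigma u_k>0$. Put $v=\sigma v_k$, $\rho=\rho_k$, and $\psi=b-u\sin\theta$. From (8) and (9),
$$
\rho^2=v^2+\psi^2-2uvy\cos\theta+y^2(u^2\cos^2\theta-v^2-b\psi+\varkappa^2)+O(y^3).
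$$
We check that, on an arc of the equator free of zeros of all four $Z_k$, the functions $\rho_\theta,\rho_{\theta\theta},\rho_{\theta y},\rho_{yy}$ span a space of dimension at least three. If $v\ne0$, then on the equator
$$
\rho=\sqrt{v^2+\psi^2},\qquad \rho_\theta=-\frac{u\psi\cos\theta}{\rho},\qquad \rho_y=-\frac{uv\cos\theta}{\rho}.
$$
These functions are analytic on the whole circle. Under $\theta\mapsto\pi-\theta$ the first is even and the other two are odd. Since $\psi$ is not constant, $1,\rho,\rho_\theta,\rho_y$ are linearly independent, and so are $\rho_\theta,\rho_{\theta\theta},\rho_{\theta y}$. If $v=0$, then up to a common sign
$$
\rho_\theta=-u\cos\theta,\qquad\rho_{\theta\theta}=u\sin\theta,\qquad\rho_{yy}=u\sin\theta+\frac{u^2+\varkappa^2-b^2}{b-u\sin\theta}.
$$
These are independent because $|b|<|\varkappa|$.

Fix a point $n_0$ of the equator. By the dimension count just made, some linear combination $f_*$ of finitely many rotated copies of $\rho$ has zero $\theta$-derivative at $n_0$ and a nonzero traceless Hessian matrix $H$ there. Include among these copies one, $f_1$, with a nonzero $\theta$-derivative at $n_0$, and put $f_2=y$.

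Let $\bar f$ be the sum of all the functions (16) over the same rotations. It vanishes on the equator, so its Hessian matrix $H_0$ at $n_0$ has $\det H_0\leqslant0$. Since $2\rho$ is a difference of two functions (16), the function $\bar f\pm pf_*+p_1f_1+p_2y$ is admissible for small $p,p_1$ and any $p_2$. For $p\ne0$,
$$
\det(H_0+pH)+\det(H_0-pH)=2\det H_0+2p^2\det H<0.
$$
So one of the functions $\bar f\pm pf_*$, corrected by a multiple of $y$, has a nondegenerate saddle at $n_0$. This proves the claim.

Take coordinates $x_1,x_2$ centred at $n_0$ along the eigenvectors of the linear part of $X_{f_0}$, with a unit of length $r$. As $r\to0$, the flows of $f_0+r(p_1f_1+p_2f_2)$, for a suitable fixed time, converge in $C^1$ to the maps
$$
(x_1,x_2)\mapsto(2x_1,x_2/2)+a, \eqno(17)
$$
and every vector $a$ is obtained in this way. Let $a$ run over a sufficiently fine finite grid in $[-3,3]^2$. Fix a small $r$, and then take $\ve$ small. We obtain maps $S_a$ with $x\leads S_a(x)$ which are as $C^1$-close to (17) on $[-10,10]^2$ as we wish.

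Any two nonempty open subsets of the square $(-1,1)^2$ are joined by a composition of these maps. Indeed, take a short segment parallel to the $x_1$ axis in the first set and mark its midpoint. At each step apply a map $S_a$ that sends the marked point to within $1/10$ of the origin. The image remains a graph over the $x_1$ axis with slope at most $1/10$. Its extent on each side of the marked point grows by a factor at least $3/2$, and we cut it off at extent $1$. After finitely many steps the extent is $1$ on both sides. In the same way, the inverse maps produce from the second set a graph of this kind over the $x_2$ axis. The two graphs intersect.

It remains to join $V$ and $V'$ to the square. If $\delta=0$, Theorems 3 and 5 give polar caps, of a radius independent of $\beta$, in which successive loops move $\bar m$ by $\ve J$ with an error less than $\ve|J|/2$. Here $J$ is a fixed nonzero horizontal vector. So every point of $D_0$ can be led out of these caps. In all cases, Theorem 6 then leads a point of $V$ into the square. It also leads a point of $\iota V'$ to $\Lambda^{-\e_2}$ with $n$ close to $-n_0$. Reversing time, we see that a point of the square leads to $V'$. All the maps involved are local diffeomorphisms. So we obtain two nonempty open subsets of the square, which are joined as above. $\square$

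\vspace{2mm}

To pass from chains to true motions we need the following form of the inclination lemma.

\thm{8} {\it There is a constant $C$, independent of $\ve$, with the following property. Let an arc through a point of the local curve $W^s(x)$ be a graph over $|\xi|\leqslant1/\ell$ with slope at most $\ell$, where $\ell\geqslant2$. For $t\geqslant C\ln\ell$, its image under $\varphi^t$ contains a graph over $|\xi|\leqslant\eta_0$ whose $C^1$ distance from the local curve $W^u(\varphi^tx)$ is at most $C\ell e^{-\lambda t/4}$.}

\prf Denote the final time by $t_*$. Keep the component, containing the point $\xi=0$, of the part of the arc that stays in $|\xi|\leqslant\eta_0$ until $t_*$. On it
$$
|\xi(t)|\leqslant\eta_0e^{-\lambda(t_*-t)/2},\qquad |\eta(t)|\leqslant\eta_0e^{-\lambda t/2}.
$$
The flow on $\Lambda$ is isometric for $\ve=0$. So the variational equations of (6) give, for the slope $p=(|d\eta|+|dz|)/|d\xi|$,
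$$
\dot p\leqslant-\lambda p/2+C_1|\eta|+C_1|\xi|p^2.
$$
As long as $C_1|\xi|p\leqslant\lambda/4$, we get $p\leqslant C_2\ell e^{-\lambda t/4}$, and hence $|\xi|p\leqslant C_2\eta_0\ell e^{-\lambda t_*/4}$. For $t_*\geqslant C\ln\ell$ the assumed inequality therefore holds up to $t_*$. The ends of the chosen part arrive at $\xi=\pm\eta_0$, and its point with $\xi=0$ arrives at $z=\varphi^{t_*}x$. This gives the estimate. $\square$

\vspace{2mm}

We can now prove the main results. They are stated in the original time.

\thm{9} {\it Let $I_1<I_2<I_3\leqslant I_1+I_2$, and let the potential $(1)$ have $\rank P\geqslant2$. For every $\delta>0$ there are $h_0$ and $K$ with the following property. For every $h>h_0$ and every sequence $n_1,n_2,\ldots\in S^2$, there are a motion of energy $h$ and instants $0=t_1\leqslant t_2\leqslant\dots$ such that
$$
|n(t_j)-n_j|<\delta,\qquad t_{j+1}-t_j\leqslant K\sqrt h\,\ln h\qquad(j=1,2,\ldots).
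$$}

\prf Say that an arc is \emph{attached} to $x\in\Lambda$ if it is a graph over $|\xi|\leqslant\eta_0$ that is $\ve^N$-close in $C^1$ to the local curve $W^u(x)$. On such an arc $n=n(x)+O(\ve)$.

Suppose that $x$ jumps to $x'$. The derivatives of the flow and the angle of intersection are controlled by fixed powers of $\ve$. Therefore, if $N$ is large in terms of $K_0$, the image of an attached arc contains an arc as in Theorem 8. For this arc $\ell$ is a fixed power of $1/\ve$, and it passes through $W^s(x'')$ with ${\rm dist}(x'',x')\leqslant\ve^2$. If $K_1$ is large, then for every $t\geqslant K_1\ln(1/\ve)$ its image under $\varphi^t$ contains an arc attached to $\varphi^tx''$. The same holds for motion along $\Lambda$ without a jump. Thus attached arcs can follow the procedure of Theorem 6.

Choose targets $x_j\in D_{\delta/8}$ with $|n(x_j)-n_j|<\delta/2$, at a distance bounded below from the boundary of $D_{\delta/8}$. Start with the local curve $W^u(x_1)$ and apply Theorem 6, with a small $\delta_1$, to each target in turn. The preimages of the successive attached arcs form a nested sequence of compact arcs. A common point of them gives the required motion. The time $\ve^{-1}\ln(1/\ve)$ in (2) corresponds to $O(\sqrt h\ln h)$ in the original units. $\square$

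\thm{10} {\it Under the assumptions of Theorem $9$, for every $\delta>0$ and every sufficiently large $h$ there is a motion of energy $h$ for which each point of $S^2$ farther than $\delta$ from $E$ is a limit point of $n(t)$ as $t\to+\infty$. If $P$ is regular, then for every sufficiently large $h$ there is a motion of energy $h$ for which each point of $S^2$ is such a limit point.}

\prf Put $D=D_\delta$ in the first case, with $\delta$ small, and $D=D_0$ in the second. We construct a trajectory whose limit set contains $D$.

For an open subset $O$ of the energy level, let $V(O)$ be the set of $x\in\Lambda$ such that $W^s(x)$ meets a trajectory passing through $O$. This set is open and invariant under the flow. Let $x\in V(O)$ be recurrent, and let a scattering map $S$ be defined at $x$. The union of the trajectories through $O$ is open and invariant. It contains an arc transversal to $W^s(\Lambda)$ at a point of the local curve $W^s(x)$. By Theorem 8 and recurrence, it contains arcs converging in $C^1$ to any compact part of $W^u(x)$. These arcs cross $W^s(\Lambda)$ on fibres of points tending to $S(x)$. Hence $S(x)\in\overline{V(O)}$.

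Recurrent points are dense, so $\overline{V(O)}$ is preserved by all scattering maps. By Theorem 7, if $V(O)$ meets $D$, then it is dense in $D$.

Take a countable base of the energy level and keep its elements that meet $D$. List them as $N_1,N_2,\ldots$, each infinitely often. Let $O_1$ be an open set meeting $D$. Suppose that $O_j$ is constructed and that $V(O_j)$ meets $D$. Choose a recurrent point $x\in V(O_j)\cap D\cap N_j$. The trajectory of some point of $O_j$ is asymptotic to the trajectory of $x$, so it enters $N_j$ at a time greater than $j$. Let $O_{j+1}$ be a neighbourhood of this point, with closure in $O_j$, all points of which enter $N_j$ at that time. Then $x\in V(O_{j+1})$, and the induction continues. A common point of the sets $O_j$ has the required trajectory. $\square$

\vspace{2mm}

Note that the assumption of distinct moments of inertia cannot be dropped. For the generalized Kovalevskaya top, the integrals $H$ and $K$ of [3] keep $|m|^2$ and $M_3^2$ constant up to $O(1)$. The third integral then keeps the function
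$$
(n,\alpha_1)^2+(n,\alpha_2)^2+2c\,(n,\alpha_1\times\alpha_2),\qquad c=M_3(0)/|m(0)|,
$$
constant up to $O(h^{-1/2})$. So $n$ stays near one curve forever. By Theorem 9, any change of the moments that makes them distinct, however small, destroys this confinement at all sufficiently high energies. We leave open the case of other dynamically symmetric bodies, and the question whether the neighbourhoods of $E$ can be filled in for every irregular $P$.

Thus, for a fast asymmetric top in constant fields, the area integral is the only obstacle to diffusion of the angular momentum over the whole sphere of directions.

\vspace{2mm}
R E F E R E N C E S
\vspace{2mm}

1.~\textit{O.\,I.\,Bogoyavlenskii}, Dokl. Akad. Nauk SSSR {\bf 275}, 1359--1363 (1984).

2.~\textit{A.\,I.\,Bobenko, A.\,G.\,Reyman, and M.\,A.\,Semenov-Tian-Shansky}, Commun. Math. Phys. {\bf 122}, 321--354 (1989).

3.~\textit{M.\,P.\,Kharlamov and A.\,Yu.\,Savushkin}, Doklady Mathematics {\bf 71} (2), 298--299 (2005).

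4.~\textit{M.\,P.\,Kharlamov and D.\,B.\,Zotev}, Regular Chaotic Dyn. {\bf 10} (1), 15--19 (2005).

5.~\textit{V.\,V.\,Kozlov}, Vestnik Moskov. Univ., Ser. I Mat. Mekh., No.~6, 99--104 (1976).

6.~\textit{S.\,L.\,Ziglin}, Trudy Moskov. Mat. Obshch. {\bf 41}, 287--303 (1980).

7.~\textit{V.\,I.\,Arnold}, Dokl. Akad. Nauk SSSR {\bf 156}, 9--12 (1964).

8.~\textit{P.\,J.\,Holmes and J.\,E.\,Marsden}, Indiana Univ. Math. J. {\bf 32}, 273--309 (1983).

9.~\textit{G.\,Benettin and F.\,Fass\`o}, Nonlinearity {\bf 9}, 137--186 (1996).

10.~\textit{G.\,Benettin, A.\,M.\,Cherubini, and F.\,Fass\`o}, Discrete Contin. Dyn. Syst. Ser. B {\bf 2}, 521--540 (2002).

11.~\textit{A.\,Delshams, R.\,de la Llave, and T.\,M.\,Seara}, Adv. Math. {\bf 217}, 1096--1153 (2008).

12.~\textit{D.\,Treschev}, J. Nonlinear Sci. {\bf 12}, 27--58 (2002).

13.~\textit{M.\,Gidea, R.\,de la Llave, and T.\,M.\,Seara}, Commun. Pure Appl. Math. {\bf 73}, 150--209 (2020).

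14.~\textit{M.\,Nassiri and E.\,R.\,Pujals}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45}, 191--239 (2012).

15.~\textit{M.\,Guardia and J.\,Paradela}, arXiv:2512.02133 (2025).

16.~\textit{J.\,Paradela}, arXiv:2605.15922 (2026).

17.~\textit{N.\,Fenichel}, Indiana Univ. Math. J. {\bf 21}, 193--226 (1971); {\bf 26}, 81--93 (1977).

18.~\textit{M.\,W.\,Hirsch, C.\,C.\,Pugh, and M.\,Shub}, Invariant Manifolds, Lecture Notes in Math. {\bf 583} (Springer, 1977).

19.~\textit{L.\,van den Dries and C.\,Miller}, Duke Math. J. {\bf 84}, 497--540 (1996).

\end{document}
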